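\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand\step[2]{\par\medskip\noindent\emph{Step #1: #2}\ }
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\spr{\operatorname{spread}}
\newcommand\av{\operatorname{av}}
\newcommand\df{\operatorname{def}}
\newcommand\Lim{\operatorname{Lim}}
\newcommand\ty{\operatorname{ty}}
\newcommand\rH{\mathrm H}
\newcommand\rI{\mathrm I}
\newcommand\rD{\mathrm D}
\newcommand\cO{\mathcal O}
\newcommand\cH{\mathcal H}
\newcommand\cS{\mathcal S}
\newcommand\cX{\mathcal X}
\newcommand\cQ{\mathcal Q}
\newcommand\sB{\mathsf B}
\newcommand\eps{\varepsilon}
\newcommand\pto{\overset{\mathrm p}{\longrightarrow}}
\newcommand\whp{w.h.p.}

\begin{document}
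\title{On the limiting spread of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spread of a connected graph is the largest variance of a Lipschitz function at a uniformly random vertex. Addario-Berry, Janson and McDiarmid showed that it is bounded for random regular graphs and for the giant component of $G_{n,c/n}$, and asked whether it converges in probability. We prove that it does, for every degree $d\ge3$ and every $c>1$. The main step is to show that random graphs with given bounded degrees converge in the local--global sense, as conjectured for regular graphs by Hatami, Lov\'asz and Szegedy. We also show that the spread of the barely supercritical giant has order $\eps^{-2}$, and that the limiting spread of the giant tends to $1/4$ as $c\to\infty$.
\end{abstract}
\maketitle

\section{Introduction}

A real function on the vertices of a graph is \emph{Lipschitz} if its values at the two ends of each edge differ by at most $1$. For a connected graph $G$, the largest variance of such a function at a uniformly random vertex is called $\spr(G)$. Alon, Boppana and Spencer \cite{ABS} introduced this parameter, which governs the isoperimetry of high Cartesian powers of $G$. They showed that the maximum is attained by an integer-valued function.

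We write $G(n,d)$ for the random $d$-regular graph and $H_{n,p}$ for the largest component of $G_{n,p}$. An event holds \whp\ if its probability tends to $1$.

\subsection{Earlier work}

Addario-Berry, Janson and McDiarmid \cite{AJM} proved that $\spr(G(n,d))$ and $\spr(H_{n,c/n})$ are bounded \whp\ for fixed $d\ge3$ and $c>1$. In the barely supercritical case $c=1+\eps$ they placed the spread between constant multiples of $\eps^{-2}$ and $\eps^{-2}\log^2(\eps^3n)$. They asked whether the spread converges for fixed $d$ and $c$ (their Problem 8.3), and whether it approaches $1/4$ for large $c$ (their Problem 8.1). We know of no later answer to either question.

The first question is an instance of a general difficulty. An optimum on a sparse random graph is usually easy to concentrate around its mean, but it is much harder to compare the means for different $n$. The interpolation method of Guerra and Toninelli \cite{GT} does this under a convexity condition; see \cite{BGT,Gam,Salez} for sparse graphs. The condition holds for independent sets and maximum cuts, but it is not available for the minimum bisection or for the spread. Bollob\'as and Riordan \cite{BR} and Hatami, Lov\'asz and Szegedy \cite{HLS} proposed notions of convergence that cover all such problems at once, and conjectured that sparse random graphs converge.

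For Gaussian spin glasses, convexity was recently removed by Ho \cite{Ho}; see also Boursier and Mourrat \cite{BM}. Both papers use a log-concavity argument of Aronow and Lopatto, for which we know no analogue on sparse graphs.

\subsection{Our results}

Our main result answers Problem 8.3 of \cite{AJM}.

\begin{theorem}\label{Tmain}
For every $d\ge3$ and every $c>1$ there are constants $\alpha_d$ and $\beta_c$ such that
\[
\spr(G(n,d))\pto\alpha_d\qquad\text{and}\qquad\spr(H_{n,c/n})\pto\beta_c .
\]
\end{theorem}

We deduce this in Section~\ref{Sspread} from the next theorem. Every colouring of a graph $G$ with $q$ colours gives a law for the coloured ball of radius $R$ around a uniform vertex. Let $\cQ_{R,q}(G)$ be the set of these laws, with the total variation metric.

\begin{theorem}\label{Tlg}
Let $G_n$ be a configuration multigraph on $n$ vertices, with degrees at most a constant $\Delta$ and with a convergent degree distribution. For all $R$ and $q$, the set $\cQ_{R,q}(G_n)$ converges in probability, in the Hausdorff metric, to a deterministic compact set. The same holds for $G(n,d)$.
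\end{theorem}

This is the local--global convergence conjectured in \cite{HLS} for random regular graphs. It implies, for example, that the minimum bisection of $G(n,d)$ divided by $n$ converges. The proof takes up Sections \ref{Spins}--\ref{Sdeg}.

In Section~\ref{Sends} we treat the two ends of the supercritical range. We remove the logarithmic gap mentioned above and answer Problem 8.1 of \cite{AJM}.

\begin{theorem}\label{Tends}
If $\eps\to0$ and $\eps^3n\to\infty$, then \whp\ $\spr(H_{n,(1+\eps)/n})=\Theta(\eps^{-2})$. Moreover, $\beta_c=\Theta((c-1)^{-2})$ as $c\downarrow1$, and $\beta_c\to1/4$ as $c\to\infty$.
\end{theorem}

The idea behind Theorem~\ref{Tlg} is as follows. Suppose that random graphs of some large order $n$ admit a certain kind of colouring. Take many independent coloured copies, and gradually replace the edges inside the copies by edges between them. The new edges are planted so as to respect the colours. The danger is that planting makes the uncoloured graph atypical. We prevent this by making the new edges imitate the old ones also with respect to what an observer of the uncoloured graph can infer about the colours. The relative entropy of the uncoloured graph then hardly grows.

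Several ingredients are borrowed. The comparison of orders $n$ and $kn$ is as in \cite{GT,Ho}, and undetectable planting goes back to \cite{AC}. Revealing random coordinates to remove correlations is due to Montanari \cite{Mon}; see also \cite{CKPZ}. Section~\ref{Smess} uses the cavity method \cite{MM} and the idea of endogeny \cite{AB}. Section~\ref{Sreplace} uses an energy increment in the manner of Szemer\'edi \cite{Sz}.

Section~\ref{Sopen} lists questions that we do not settle. Throughout, $\av$ denotes an average, $\|\cdot\|$ is the $\ell^1$ norm, and $o_\delta(1)$ tends to $0$ with $\delta$.

\section{Entropy and pins}\label{Spins}

We write $\rH$, $\rI$ and $\rD$ for entropy, mutual information and relative entropy. We use three standard facts.

\begin{enumerate}
\item[(E1)] If the observation $\cO'$ determines $\cO$, then by Pinsker's inequality
\[
\E\|\P(Y\in\cdot\mid\cO')-\P(Y\in\cdot\mid\cO)\|\le\sqrt{2\,\rI(Y;\cO'\mid\cO)} .
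\]
\item[(E2)] A law $P$ can be coupled with a product law $Q$ on $N$ coordinates so that the expected number of differences is at most $\sqrt{N\,\rD(P\|Q)/2}$ (Marton \cite{Mar}). In particular, a vector with law $Q$ has a copy that is independent of a given variable $Y$ and differs from it in at most $\sqrt{N\,\rH(Y)/2}$ places on average.
\item[(E3)] If two random words of length $N$ over a fixed alphabet differ in $\delta N$ places on average, then the record of these places and of both letters there has entropy $o_\delta(1)N$.
\end{enumerate}

Let $\xi$ be a random element of $A^V$, where $A$ is finite and $|V|=N$, and let $\cO$ be an observation. A \emph{pin} reveals $v$ and $\xi_v$ for an independent uniform $v\in V$. Let $\cO_p$ be $\cO$ together with a Poisson number of pins of mean $pN$, so that each vertex is pinned independently with probability $1-e^{-p}$. Put
\[
g(p)=\rH(\xi\mid\cO_p)/N,\qquad h(p)=\av_v\rH(\xi_v\mid\cO_p).
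\]
Then $g'=-h$, and $h$ is decreasing with values in $[0,\log|A|]$.

\begin{lemma}\label{Lpin}
\textup{(a)} Let $\cO^*$ be $\cO$ together with a number of pins that is uniform on $\{0,\dots,M-1\}$. If $Z$ is chosen before the pins, then
\[
\av_v\rI(\xi_v;Z\mid\cO^*)\le\rI(\xi;Z\mid\cO)/M .
\]
If $P$ and $P'$ are two laws for $(\xi,\cO)$, then
\[
\E_P\av_v\rD\bigl(P(\xi_v\in\cdot\mid\cO^*)\,\big\|\,P'(\xi_v\in\cdot\mid\cO^*)\bigr)\le\rD(P\|P')/M .
\]
\textup{(b)} For every $Z$ and all $p\ge0$ and $q>0$,
\[
\av_v\rI(\xi_v;Z\mid\cO_p)\le h(p)-h(p+q)+\rI(\xi;Z\mid\cO_p)/(qN).
\]
\end{lemma}

\begin{proof}
Part (a) is the chain rule for $M$ successive pins. For (b), define $g_Z$ and $h_Z$ on $[p,\infty)$ by conditioning also on $Z$, with the further pins independent of $Z$. Then
\[
qh_Z(p)\ge g_Z(p)-g_Z(p+q)\ge g(p)-g(p+q)-\rI(\xi;Z\mid\cO_p)/N,
\]
and $g(p)-g(p+q)\ge qh(p+q)$.
\end{proof}

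\section{Blocks and layers}\label{Sblocks}

Fix a finite set $S$ of \emph{spins}. Each spin $s$ has a \emph{colour} $\chi(s)$ and, for every colour $j$, an integer \emph{demand} $a(s,j)\ge0$. Given a multigraph $G$ and spins $\sigma_v$ on its vertices, let $N_j(v)$ be the number of edge-ends at $v$ whose other end has colour $j$. The \emph{defect} is
\[
\df(G,\sigma)=\sum_v\sum_j|N_j(v)-a(\sigma_v,j)| .
\]
Adding an edge changes it by at most $2$. Let $\Pi_{N,\theta}$ be the law of the multigraph on $N$ vertices in which each ordered pair independently receives a Poisson number of edges with mean $\theta/N$.

\begin{theorem}\label{Ttransfer}
For infinitely many $n$, let $\cX_n$ be a set of lists $X=(X_1,\dots,X_m)$ of ordered pairs from $[n]$, where $m/n\to\gamma>0$ and $|\cX_n|\ge e^{-\kappa n-o(n)}n^{2m}$. Suppose that each $X\in\cX_n$ has maximum degree at most $\Delta$ and has a spin assignment $\sigma(X)$ of defect $0$.

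Let $\eps>0$ and $N_j\to\infty$. Then there are arbitrarily large $n$ for which the following holds, for some $\theta$ and infinitely many $j$. With $k=\lfloor N_j/n\rfloor$ and $N=kn$, there is a random pair $(G,\sigma)$ on $[k]\times[n]$ such that the restriction of $\sigma$ to each copy of $[n]$ is one of the $\sigma(X)$, and
\[
\E\df(G,\sigma)\le\eps N,\qquad\rD(G\,\|\,\Pi_{N,\theta})\le(\kappa+\eps)N .
\]
\end{theorem}

We prove this in Section~\ref{Sreplace}. Until then, $\Lim$ means the limit as $k=\lfloor N_j/n\rfloor\to\infty$, followed by the limit as $n\to\infty$, both along fixed free ultrafilters. No alphabet depends on $n$ or $k$.

\subsection{Programs}

A \emph{block} is a copy of $[n]$ with a random \emph{seed} $X\in\cX_n$. We call $X_1,\dots,X_m$ its \emph{inner edges}. Each index $e\le m$ has a \emph{mark}, which is an infinite sequence of independent uniform variables in $[0,1]$. A \emph{mark set} is a finite union of rational boxes in finitely many coordinates. Only finitely many mark sets are in use at any time, and we identify a mark with its atom in the algebra that they generate.

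Each vertex has a \emph{label} $\xi_v$, initially $\sigma(X)_v$. The \emph{state} of the block consists of its seed, marks and labels. A \emph{program} is a finite list of instructions. Each instruction appends a finite-valued coordinate to every label, independently for different vertices given the state. There are three kinds.

\begin{enumerate}
\item[(I1)] \emph{Count.} Append the number of inner edge-ends at $v$ whose mark lies in a given mark set and whose other end has a given spin.
\item[(I2)] \emph{Noise.} Append a sample from $\Lambda_n(\cdot\mid\xi_v)$, where $\Lambda_n$ is a stochastic matrix that may depend on $n$.
\item[(I3)] \emph{Inference.} The data are a mark set, a function $f$ on labels, a rational $\delta>0$, an integer $J$, a family of functions on labels (\emph{views}) with positive rational probabilities, and a nonempty subfamily. Do the following afresh for each $v$.

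Give every vertex $u$ an independent random view $g_u$, with $g_v$ conditioned to lie in the subfamily. Take a number of pins on $(f(\xi_u))_u$ that is uniform on $\{0,\dots,\lceil\delta n\rceil-1\}$. Compute the conditional law of $f(\xi_v)$ given the marks, the inner edges with marks in the mark set, all the pairs $(g_u,g_u(\xi_u))$, and the pins. Append a rounding of this law to precision $1/J$.
\end{enumerate}

Here \emph{rounding} means a fixed Lipschitz Markov kernel from the simplex to a finite subset of it, moving each point by at most $1/J$. Barycentric coordinates in a fine triangulation give such a kernel. The conditional law in (I3) refers to the law of the seed and to the preceding instructions.

\begin{lemma}\label{Lhom}
There are sets $\cX_n'\subseteq\cX_n$ of relative size $e^{-o(n)}$ such that, if the seed is uniform on $\cX_n'$, then for every program the empirical distribution $\pi_n$ of the labels satisfies $\E\|\pi_n-\E\pi_n\|\to0$.
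\end{lemma}

\begin{proof}
\step1{Stability.}
Consider two programs that differ only in their matrices, by at most $\eta$, and in the seed laws $P^1$ and $P^2$ to which their inference instructions refer. Run both on a single seed with law $P$, where $\rD(P\|P^i)=o(n)$. Suppose that the two runs are coupled up to some instruction, that their marks differ on $O(\sqrt n)$ edges on average, and that their labels differ at no more than $\eta n$ vertices on average. Let $Q_v^1$ and $Q_v^2$ be the laws of the next coordinates at $v$, given the respective states. We claim that
\begin{equation}\label{stab}
\limsup_n\ \E\av_v\|Q_v^1-Q_v^2\|=o_\eta(1),
\end{equation}
uniformly in the matrices.

This is clear for (I1) and (I2). For (I3), use the same views and pin positions in both runs, and at first do not condition $g_v$. By the second part of Lemma~\ref{Lpin}(a), the law computed in each run is on average within $o(1)$ of the true conditional law under $P$.

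Let $Z$ record all differences between the two states, together with the inner edges whose marks differ. By (E3), $\rH(Z)\le o_\eta(1)n+O(\sqrt n\log n)$. By the first part of Lemma~\ref{Lpin}(a) and (E1), conditioning also on $Z$ changes the true conditional laws by $o_\eta(1)+o(1)$ on average. Given $Z$, each of the two observations determines the other. So the resulting laws coincide at every vertex where the labels agree. Conditioning $g_v$ and rounding cost only constant factors, and \eqref{stab} follows.

\step2{Concentration given the seed.}
Take one program, with seed laws as in Step 1, and let $Y$ be $\pi_n$ rounded to a fixed precision. We construct a second run on the same seed which, given the seed, is independent of $Y$.

First couple the marks by (E2). Now suppose that the runs have been coupled up to some instruction, with $o(n)$ differences. Given $Y$ and the present state of the first run, its next coordinates have expected relative entropy at most $\rH(Y)=O(1)$ with respect to $\prod_vQ_v^1$. By (E2) and \eqref{stab}, we can couple them with a sample from $\prod_vQ^2_v$ with $o(n)$ differences.

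At the end the two empirical distributions differ by $o(1)$, and given the seed the second is independent of $Y$. Since the precision was arbitrary, $\E\|\pi_n-\E[\pi_n\mid X]\|\to0$.

\step3{Choice of the seeds.}
Enumerate the programs whose matrices are rational and independent of $n$, and let their inference instructions refer to the uniform law on $\cX_n$. Classify the seeds by the values of $\E[\pi_n\mid X]$ for the first $J$ programs, to precision $1/J$. Let $J\to\infty$ so slowly that there are $e^{o(n)}$ classes, and let $\cX'_n$ be a largest class. By Step 2, the conclusion holds for each of these programs when it is run on a uniform seed from $\cX'_n$.

Now take any program, referring to the uniform law on $\cX_n'$. We may pass to a subsequence along which its matrices converge. Applying \eqref{stab} to each instruction in turn, we can couple it with one of the enumerated programs so that the labels differ on an arbitrarily small proportion of the vertices.
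\end{proof}

From now on the seed is uniform on $\cX_n'$.

\subsection{Systems}

A \emph{system} is obtained from $k$ independent blocks, on $N=kn$ vertices in all, by finitely many operations of the following kinds.

\begin{enumerate}
\item[(O1)] Carry out an instruction independently in every block.
\item[(O2)] Add a \emph{layer} of duration $s$, with a weight function $w$ from pairs of labels to $[0,T]$. During a time interval of length $s$, each ordered pair $(u,v)$ of the $N$ vertices is \emph{proposed} at rate $T/N$. If $u\ne v$ and no earlier proposal of this layer meets $u$ or $v$, the proposal is accepted with probability $w(\xi_u,\xi_v)/T$. The layer is the set of accepted pairs, which is a directed matching. Each vertex appends whether it is matched and, if so, the direction of its edge and the label of its partner.
\item[(O3)] \emph{Exchange}: each vertex appends the current labels of its partners in all layers.
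\end{enumerate}

A \emph{port} is a vertex together with a layer in which it is matched. Its \emph{type} consists of the layer, the direction, and the labels of both ends when they were last communicated. The type is a function of the label of the vertex. The partner of a port of type $y$ has a determined type $\bar y\ne y$.

The next lemma associates a program with every system. Inference instructions in (O1) refer to the program associated with the system built so far.

\begin{lemma}\label{Lsys}
Every system has the following properties, for fixed $n$ and $k\to\infty$.
\begin{enumerate}
\item[(a)] The blocks are exchangeable. The empirical distribution of their states converges in probability to the law produced by a program.
\item[(b)] Given the states, the ports of type $y$ are matched to those of type $\bar y$ by uniform bijections, independently for different pairs $\{y,\bar y\}$.
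\item[(c)] Let $Y$ be a random variable with a bounded number of values. There is a copy of the system, independent of $Y$, whose states and edges differ from the original ones at $O(k^{2/3})$ blocks on average. This remains true if the edges carry independent coin tosses.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a) and (b) by induction. Operation (O1) does not look at the matchings. A new layer depends only on the labels, and its law is invariant under permutations of vertices with equal labels. An exchange splits each uniform bijection into uniform bijections between the refined types. This proves (b).

In (O2) and (O3), the coordinates appended at the vertices of any two fixed blocks are asymptotically independent given the states. The law of each depends only on the label of its vertex and on the limiting label frequencies for this $n$. Thus these operations act on a block as instructions (I2), and (a) follows from Chebyshev's inequality.

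For (c), the system is a function of $k$ independent variables. The $i$th consists of all the randomness in block $i$ and all proposals starting there. By (E2) we obtain the copy by changing $O(\sqrt k)$ of them on average. Only blocks within a bounded distance of a changed block, in the union of the two proposal graphs, are affected. These graphs have maximum degree at most $\log k$, except with probability $o(1/k)$.
\end{proof}

By (a) and (b), the neighbourhoods of finitely many fixed blocks converge to independent copies of a branching process, which we call \emph{the tree}. Its root has the program law. Behind a port of type $y$ lies a block together with a port of type $\bar y$, drawn from the program law biased by the number of such ports. Given the state of a block, the subtrees behind its ports are independent, and their laws depend only on the types.

\section{Conditional laws from local messages}\label{Smess}

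An \emph{observer} of a system sees all the marks, the inner edges with marks in some mark set, some of the layers, and a fixed function of each label. We show that what an observer infers can be written into the labels by the operations of Section~\ref{Sblocks}. Lemma~\ref{Lhom} will then apply to these inferences.

\begin{lemma}\label{Lmess}
Let $\cO$ be an observer of a system with labels $\xi\in A^N$. Let $\tau_v$ be a function of $\xi_v$, and let $\eps>0$. There are $p>0$ with $p\log|A|\le\eps$, and an extension of the system whose labels contain probability vectors $\mu_v$, such that
\[
\Lim\E\av_v\|\mu_v-\P(\tau_v\in\cdot\mid\cO_p)\|\le\eps,\qquad\Lim\rH(\mu\mid\cO_p)/N\le\eps .
\]
Here $\cO_p$ has pins on $\xi$. The extension uses no mark sets other than those of the system and of $\cO$.
\end{lemma}

\begin{proof}
Choose a small $p>0$ at which the monotone function $\Lim h$ is continuous, and record the pinned vertices by (I2). Let $x_v=\P(\xi_v\in\cdot\mid\cO_p)$.

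For a small rational $\delta>0$, write $Y\approx Y'$ if
\[
\Lim\E\av_v\|Y_v-Y_v'\|=o_\delta(1),
\]
where $v$ runs over block $1$. It suffices to construct labels $\hat x\approx x$. Indeed, partition the simplex into small cells whose boundaries are null for the limiting law of $x_v$. Let $\mu_v$ be the $\tau$-marginal of a fixed point in the cell of $\hat x_v$. This cell contains $x_v$ for all but a proportion $o_\delta(1)$ of the vertices, so both bounds follow for small $\delta$, using (E3).

\step1{Small changes to the observation.}
Let $L$ be the number of layers seen by $\cO$, and let $r=\lceil1/\delta\rceil$. \emph{Erase} each edge of these layers independently with probability $\delta$. The ports of an erased edge remain visible, but their pairing does not.

Let $\sB_i$ be the ball of radius $r$ around block $i$ in the graph of blocks formed by the unerased edges. It is taken together with its states, pins and erasures, but without the names of its blocks. For fixed $n$ it has finitely many possible values. Let $\ell\le\log k$ tend to infinity slowly with $k$.

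Let $\cO^-_p$ be obtained from $\cO_p$ by making the erasures, and by omitting all data on the blocks of $\sB_2,\dots,\sB_\ell$ and on the edges meeting them. Let $\cO^+$ consist of $\cO_p$, the erasures, the states in $\sB_2,\dots,\sB_\ell$, and $\lceil\delta n\rceil$ \emph{further pins} in each block. We claim that
\begin{equation}\label{sandwich}
\Lim\av_v\bigl(\rH(\xi_v\mid\cO_p^-)-\rH(\xi_v\mid\cO^+)\bigr)=o_\delta(1).
\end{equation}

The observation $\cO^+$ adds $O(\delta N)$ information about $\xi$ to $\cO_p$. So Lemma~\ref{Lpin}(b) with $q=\sqrt\delta$ compares $\cO^+$ with $\cO_p$.

In the other direction, by Lemma~\ref{Lsys}(b) the erased edges carry at most $\log|A|$ information about $\xi$ each. The omitted data have entropy $o(k)$. Let $g^-$ and $h^-$ be the functions of Section~\ref{Spins} for the reduced observation and the labels outside the omitted blocks. Then $\Lim|g^--g|=O(\delta)$ at every pin rate. Hence
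\[
\Lim h^-(p)\le\Lim\frac{g^-(p-q)-g^-(p)}q\le\Lim h(p-q)+O(\delta/q).
\]
This proves \eqref{sandwich}. By exchangeability it also holds when $v$ runs over block $1$ only. By (E1), every observation between $\cO_p^-$ and $\cO^+$ gives conditional laws $\approx x$.

\step2{Reduction to the tree.}
In this step $n$ is fixed, and all errors tend to $0$ as $k\to\infty$. With high probability $\sB_1,\dots,\sB_\ell$ are disjoint trees with no unerased edges between them, and their empirical distribution is close to the law of the tree.

Call the remaining blocks, with their states and the unerased edges among them, the \emph{outside}. Let $U$ be the set of outside ports joined to the balls by unerased edges. The balls are exchangeable given the outside. So $\sB_1$ is asymptotically independent of the outside, in total variation. Given the outside and the balls, the boundary ports of the balls are matched to $U$ uniformly subject to their types.

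Each type that occurs with positive limiting probability makes up an asymptotically constant, positive proportion of $U$. Thus the partners of the boundary ports of $\sB_1$ are asymptotically independent uniform samples from the ports of the appropriate types in $U$.

Let $\cO^{\rm out}$ consist of what $\cO_p^-$ shows of the outside, the set $U$, and pins on the types in $U$. The number of these pins is uniform on $\{0,\dots,\lceil\sqrt\ell\,\rceil-1\}$. By Lemma~\ref{Lpin}(a), the types of any bounded number of uniform ports of $U$ are asymptotically independent given $\cO^{\rm out}$.

Consequently the joint law of $\sB_1$, $\cO^{\rm out}$ and the partners is within $o(1)$, in total variation, of the following \emph{tree model}. The ball has the law of the tree and is independent of $\cO^{\rm out}$. Each boundary port, of type $y$ say, independently receives a symbol with law $\Lambda(\cdot\mid y)$, where the channel $\Lambda$ is a function of $\cO^{\rm out}$. The symbol is the name of the partner, and $\Lambda(u\mid y)$ is proportional to the conditional probability that $u\in U$ has type $\bar y$.

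In the tree model, let $\cS$ consist of $\Lambda$, the boundary symbols, and what the observer sees of the ball. Let $\cS^+$ include also the further pins in the ball. Let $x^\cS$ and $x^{\cS^+}$ be the corresponding conditional laws of the labels in the root block.

The pins on $U$ miss the partners of $\sB_1$ with high probability. Apart from this event and irrelevant names, both observations, taken together with $\cO^{\rm out}$, lie between $\cO^-_p$ and $\cO^+$. Therefore
\begin{equation}\label{tree}
x\approx x^\cS\approx x^{\cS^+}.
\end{equation}

\step3{The boundary can be forgotten.}
Fix $\Lambda$. Generate the tree model from independent variables, one for each possible position of a block and one for each possible boundary symbol. Each block is a function of its own variable and of the type of the port leading to it.

If a vertex has a further pin, then the types of its ports are known. So $x^{\cS^+}$ does not depend on the variables behind those ports. Call these variables \emph{cut off}. The path to a boundary variable passes through $r+1$ blocks, so that variable is cut off with probability at least $1-e^{-\delta r}\ge1/2$.

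Expand $x^\cS$ in its orthogonal (Efron--Stein) decomposition. Given the positions of the further pins, $x^{\cS^+}$ is orthogonal to every component that involves a variable that is cut off. Hence the components that involve a boundary variable have total squared norm at most $2\E\|x^\cS-x^{\cS^+}\|_2^2$. By \eqref{tree},
\begin{equation}\label{forget}
x^\cS\approx\E[x^\cS\mid\sB_1,\Lambda].
\end{equation}

We next remove the dependence on $\Lambda$. Let $x^i$ be the restriction of $x$ to block $i$. Let $\Sigma$ be the array with entries
\[
\Sigma_{\mathsf b}=\av_{i\le k}\mathbf 1[\sB_i=\mathsf b]\,x^i,
\]
with norm $n^{-1}\sum_{\mathsf b}\|\Sigma_{\mathsf b}\|$. Apply Lemma~\ref{Lsys}(c), with $Y$ equal to $\Sigma$ rounded to precision $\delta$.

The record $Z$ of the differences between the two copies has entropy $o(k)$. By Lemma~\ref{Lpin}(b), conditioning on $Z$ has a negligible effect on $x$ in either copy. Given $Z$, the two conditional laws agree outside the changed blocks. So the two copies have nearly the same $\Sigma$. As the second is independent of $Y$, we get $\Lim\E\|\Sigma-\E\Sigma\|=O(\delta)$.

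By exchangeability, the same holds if the average defining $\Sigma$ is taken over $i\le\ell$ only. Condition this shorter average on $\cO^{\rm out}$, which is symmetric in the $\ell$ roots. We find that the array $\E[\mathbf 1[\sB_1=\mathsf b]\,x^1\mid\cO^{\rm out}]$ is on average within $O(\delta)$ of $\E\Sigma$. Put $F(\mathsf b)=\E[x^1\mid\sB_1=\mathsf b]$. Since $\sB_1$ is asymptotically independent of $\cO^{\rm out}$, \eqref{tree} and \eqref{forget} now give
\begin{equation}\label{local}
x\approx x^\cS\approx F(\sB_1).
\end{equation}
For each $n$ and $k$, use Markov's inequality to fix one value of $\Lambda$ for which $x^{\cS^+}\approx x^\cS\approx F(\sB_1)$ in the tree model.

\step4{Messages from a finite alphabet.}
Each port in the $L$ layers draws a symbol from $\Lambda$. Its incoming message $z^0$ is a rounding of the conditional law of its type given this symbol, its layer and its direction. This is an instruction (I2).

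Suppose that the incoming messages $z^l$ are defined. Each port computes an outgoing message by (I3), with $f$ the original label $\xi$. The views show what $\cO_p$ sees of a vertex, including which ports it has, and show each incoming message $z^l$ independently with probability $1-\delta$. The view at the sending vertex is conditioned to hide the message arriving at the sending port. An exchange delivers the outgoing messages, and these are the $z^{l+1}$. Finally, each vertex $v$ computes $\hat x_v$ from the messages $z^r$ by (I3), with no conditioning of its view.

On the tree, the computation of $\hat x_v$ uses each block once. Its random views amount to independent erasures, and its pins may be taken from among the further pins. So it can be carried out within the tree model.

Consider a typical port with a given layer and direction. Let $Y$ be its type, and let $S^l$ be what $\cS$ sees behind it when the boundary is $l$ blocks away. Let $e_l$ be the sum of $\rI(Y;S^l\mid z^l)$ over layers and directions, weighted by the mean numbers of such ports per vertex. By the uniform continuity of entropy, we can make the information lost in each rounding at most any given $\eta>0$, uniformly in $n$. Thus $e_0\le L\eta$.

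Let $O$ denote what is seen of a single block, including its erasures. Given the state of the block, the pairs $(S^l_i,z^l_i)$ at its unerased ports $i$ are independent, with laws depending only on the types. By subadditivity, and the concavity of $\rI(Y;S^l\mid z^l)$ in the law of $Y$,
\[
\rI\bigl(\xi;(S_i^l)_i\bigm|O,(z_i^l)_i\bigr)\le ne_l .
\]
Lemma~\ref{Lpin}(a) gives
\begin{equation}\label{suff}
\av_v\rI\bigl(\xi_v;(S_i^l)_i\bigm|O,(z_i^l)_i,\text{pins}\bigr)\le e_l/\delta .
\end{equation}
Conditioning on the erasure of one specified port at $v$ costs a factor $1/\delta$. Hence $e_{l+1}\le L(e_l/\delta^2+\eta)$. We may therefore choose $\eta$, independently of $n$, so that $e_r\le\delta^2$.

By \eqref{suff} with $l=r$ and by (E1), $\hat x$ is close to the conditional law given $\cS$, the messages $z^r$ and the pins. Up to independent randomness, this observation lies between $\cS$ and $\cS^+$. So $\hat x\approx x^\cS\approx F(\sB_1)$ in the tree model.

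To return to the system, replace the matrix that generates $z^0$ by its limit in $k$. For fixed $n$, this changes the joint law of the ball and $\hat x_v$ by $o(1)$. In the system, the erasures used to compute $\hat x_v$ are independent of everything constructed earlier, as were those of Step 1. Local convergence and \eqref{local} now give $\hat x\approx F(\sB_1)\approx x$.
\end{proof}

\section{Replacing inner edges by layers}\label{Sreplace}

A \emph{stage} is a system in which the inner edges with marks in some mark set, and some of the layers, are declared \emph{visible}. They form a multigraph $G$. All entropies below are conditional on the marks.

Under the \emph{null law}, the visible inner edges are uniform pairs in their blocks, a visible layer of duration $s$ has law $\Pi_{N,s}$, and all these are independent. For a collection $\cO$ of inner edges and layers, let $\rD(\cO\mid Z)$ be the expected relative entropy of its conditional law given $Z$ with respect to the null law. Then
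\begin{gather*}
\rD(\cO\mid Z)=\rD(\cO)+\rI(\cO;Z),\\
\rD(\cO,\cO'\mid Z)=\rD(\cO\mid Z)+\rD(\cO'\mid\cO,Z).
\end{gather*}
For the visible collection $\cO$, put
\[
K=\Lim\frac{\rD(\cO)}N,\qquad K^\sigma=\Lim\frac{\rD(\cO\mid\sigma)}N,\qquad\mathcal E=\Lim\frac{\E\df(G,\sigma)}N .
\]
Let $\rho$ be the limiting number of visible inner edges per vertex.

We need two bounds on relative entropy. First, let $E$ be a set of inner edges determined by the marks, and let $\Theta$ be a function on pairs of vertices that is determined by $Z$. Subadditivity of entropy and the Gibbs variational inequality give
\begin{equation}\label{innerbd}
\rD(X_E\mid Z)\ge\E\sum_{e\in E}\Bigl(\Theta(X_e)-\log\av_{u,v}e^{\Theta(u,v)}\Bigr),
\end{equation}
where $u,v$ run over the block of $e$.

Second, put $\phi(x)=x\log x-x+1$. A point process with intensity $\lambda$, in its own filtration, relative to a Poisson process has relative entropy $\E\int\phi(\lambda)$, the integral being against the Poisson intensity \cite{Bre}. Let $F$ be a layer of duration $s$ that is generated after $Z$, and let $\hat F$ be $F$ with its arrival times. Given everything earlier, the relative intensity of $\hat F$ is $w(\xi_u,\xi_v)$, except on an expected proportion $O(Ts+1/N)$ of the pairs, where it vanishes. By Jensen's inequality and the uniform continuity of $\phi$ on $[0,T]$,
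\begin{equation}\label{layerbd}
\Lim\frac{\rD(F\mid Z)}{sN}\le\Lim\E\av_{u,v}\phi\bigl(\E[w(\xi_u,\xi_v)\mid Z,\hat F]\bigr)+o_s(1).
\end{equation}
The error depends only on $s$ and $T$. Also, $\hat F$ carries at most $sN\max_{[0,T]}\phi$ information about the labels, given $Z$.

\begin{lemma}\label{Lstep}
For each rational $\eps\in(0,1/10)$ there is $t_*>0$ with the following property. Given a stage with $\rho>0$, there are $t\ge t_*$ and a new stage, with parameters $\rho'=(1-t)\rho$, $K'$, $K'^\sigma$ and $\mathcal E'$, such that one of the following holds:
\begin{align*}
&\textup{(a)}\quad K'\le K,&&K'^\sigma\le K^\sigma-\rho t/\eps,&&\mathcal E'\le\mathcal E+2\rho t;\\
&\textup{(b)}\quad K'\le K+O(\eps\rho t),&&K'^\sigma\le K^\sigma+2\rho t,&&\mathcal E'\le\mathcal E+O(\eps\rho t).
\end{align*}
The implied constants are absolute.
\end{lemma}

\begin{proof}
\step1{Batches.}
Let $T=\exp(1+2\eps^{-3})$. Choose an integer $I$ with $\sqrt{4/(\eps I)}\le\eps/\log(T+1)$, and a rational $t_0\in(0,1)$ with $\gamma T^2t_0\le\eps$. Put $t_i=\eps^it_0$ and $t_*=t_I$.

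Let $U_e$ be a coordinate of the marks that has not been used so far. Let $E_i$ be the set of visible inner edges with $U_e\le t_i$, and let $G_i=G-E_i$. Let $\cH_i$ consist of $\sigma$, the marks, and the visible data other than $X_{E_i}$.

Hiding $E_i$ lowers $K^\sigma$ by $R_i=\Lim\rD(X_{E_i}\mid\cH_i)/N$, and does not increase $K$. If $R_i\ge\rho t_i/\eps$ for some $i\le I$, this gives (a). So assume that $R_i<\rho t_i/\eps$ for all $i\le I$.

\step2{Classes.}
Let $\Omega$ denote the entire given system, including the marks. We extend it in rounds so as to define \emph{classes} $\tau^0_v,\dots,\tau_v^I$, which are functions of the labels. They will have the following properties.
\begin{enumerate}
\item[(P1)] The class $\tau_v^i$ determines $\sigma_v$, the earlier classes of $v$, and the set of colours $j$ with $N_j(v)<a(\sigma_v,j)$ in $G_i$.
\item[(P2)] The construction up to $\tau^i$ involves $U_e$ only through $\max(U_e,t_i)$.
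\item[(P3)] $\Lim\rI(\tau^i;\Omega\mid\cH_i)/N\le\rho t_Ii/I$.
\end{enumerate}
Let $\tau^0$ consist just of the data in (P1). They are determined by $\cH_0$, and are available from (I1) and the types of the ports.

By Lemmas \ref{Lhom} and \ref{Lsys}(a), the labels have the same limiting distribution in almost every block. Write $\E_\pi$ for expectation over two independent samples from this distribution.

Let $W_i$ be the density, with respect to the classes of these two samples, of the limiting law of $(\tau^i_u,\tau^i_v)$ for a typical edge $(u,v)\in E_i$. It exists because the seeds have bounded degrees. By (P2), that law is unchanged if the edge is taken from $E_{i+1}$. So $W_0,W_1,\dots$ is a martingale under $\E_\pi$.

Apply \eqref{innerbd} with $\Theta=\log(W_i+\eta)$, and let $\eta\to0$. With (P3) this gives
\begin{equation}\label{energy}
\rho t_i\,\E_\pi\phi(W_i)\le\Lim\rD(X_{E_i}\mid\cH_i,\tau^i)/N\le R_i+\rho t_i .
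\end{equation}
Thus $\E_\pi\phi(W_i)\le2/\eps$. Put $w_i=\min(W_i,T)$. Since $\phi(x)\ge x(\log T-1)$ for $x\ge T$,
\begin{equation}\label{trunc}
\E_\pi(W_i-w_i)\le\eps^2 .
\end{equation}

\step3{One round.}
Suppose that $\tau=\tau^i$ has been defined, with values in a finite set $C$, and write $w=w_i$. Choose $\eta>0$ very small in terms of everything fixed so far. In the rest of the proof, $o(1)$ means $o_\eta(1)$.

Choose an integer $J\ge\eta^{-1}\log|C|$, and then $q\in(0,1)$ with $Jq\log|C|\le\eta$. Then choose an integer $b$ so large that $s=\rho(t_i-t_{i+1})/b$ satisfies $s\max_{[0,T]}\phi\le q\eta$.

Add layers $F_1,\dots,F_b$, each of duration $s$ and with weight $w(\tau_u,\tau_v)$. For $0\le a\le b$, put $u_a=t_i-a(t_i-t_{i+1})/b$. Let $\cO_{a,a'}$ consist of the old visible layers, the visible inner edges with $U_e>u_a$, and $F_1,\dots,F_{a'}$. For $a<b$, let $\cO^a$ be $\cO_{a,b-a-1}$ together with pins on $\tau$ at rate $p$. The pins are the same for all $a$, and are recorded by (I2).

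We choose $p\in\{0,q,\dots,(J-1)q\}$ so that $\av_a\Lim(h_a(p)-h_a(p+q))\le\eta$, where $h_a$ is the function $h$ for $\tau$ and $\cO_{a,b-a-1}$. This is possible by the pigeonhole principle. By Lemma~\ref{Lpin}(b),
\begin{equation}\label{generic}
\av_a\Lim\av_v\rI(\tau_v;Z_a\mid\cO^a)=O(\eta)
\end{equation}
for any variables $Z_a$ with $\Lim\rI(\tau;Z_a\mid\cO^a)/N=O(q\eta)$.

Let $y_v^a=\P(\tau_v\in\cdot\mid\cO^a)$. Apply Lemma~\ref{Lmess} to each $\cO^a$ in turn, with error $q\eta/b$, and call the resulting labels $\mu^a$. By \eqref{generic},
\begin{equation}\label{muy}
\av_a\Lim\E\av_v\|\mu_v^a-y_v^a\|=o(1).
\end{equation}
Let $\tau^{i+1}_v$ consist of $\tau_v$, all the $\mu_v^a$, and the data required by (P1). Then (P2) holds.

To check (P3), note that the new layers and all pin positions depend on $\Omega$ only through $\tau$. Given these, $\tau$ and $\cH_{i+1}$, all the $\cO^a$ are known. By Lemma~\ref{Lmess}, the values of the additional pins and the labels $\mu^a$ then have total entropy at most $2\eta N$ in the limit. Also $\rI(\tau;\Omega\mid\cH_{i+1})\le\rI(\tau;\Omega\mid\cH_i)$, since $\cH_{i+1}$ refines $\cH_i$ and is a function of $\Omega$. So (P3) holds if $\eta$ is small enough.

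\step4{A good round does not raise $K$.}
By \eqref{energy}, some $i<I$ has $\E_\pi\phi(W_{i+1})-\E_\pi\phi(W_i)\le2/(\eps I)$. The left side is a relative entropy, so Pinsker's inequality gives
\begin{equation}\label{plateau}
\E_\pi|W_{i+1}-W_i|\le\eps/\log(T+1).
\end{equation}
Fix this $i$, put $t=t_i$, and use the notation of that round. In the new stage we hide $E_i$ and make $F_1,\dots,F_b$ visible. Thus its visible data are $\cO_{0,b}$, while those of the old stage include $\cO_{b,0}$.

Let $B_a$ be the set of visible inner edges with $u_{a+1}<U_e\le u_a$. It has about $sN$ elements. Conditioning on the pins on $\tau$ changes any $\rD$ by at most $\eta N$. So the chain rule gives
\begin{equation}\label{telescope}
K'-K\le\eta+\sum_{a=0}^{b-1}\Lim\frac{\rD(F_{b-a}\mid\cO^a)-\rD(X_{B_a}\mid\cO^a)}N .
\end{equation}
We estimate the two terms. All errors $o(1)$ below are meant after averaging over $a$.

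For probability vectors $y,y'$ on $C$, put
\[
\lambda(y,y')=\sum_{\tau,\tau'}y(\tau)\,w(\tau,\tau')\,y'(\tau').
\]
Let $\lambda_a$ be $\lambda$ evaluated at the labels $\mu^a$ of the two independent samples. For every Lipschitz function $\psi$ we have
\[
\E\bigl[\mathbf 1[\tau_v=\tau]\,\psi(y_v^a)\bigr]=\E[y_v^a(\tau)\,\psi(y_v^a)] .
\]
Use this for each sample in turn, together with \eqref{muy}. With $\Theta_a=\log(\eps+\lambda_a)$, we obtain
\begin{equation}\label{calib}
\E_\pi w=\E_\pi\lambda_a+o(1),\qquad\E_\pi[w\Theta_a]=\E_\pi[\lambda_a\Theta_a]+o(1).
\end{equation}

Apply \eqref{generic} with $Z_a=\hat F_{b-a}$, and again with $Z_a$ equal to $\hat F_{b-a}$ together with the class of one uniform vertex. By (E1), for most pairs $u,v$ the law of $(\tau_u,\tau_v)$ given $\cO^a$ and $\hat F_{b-a}$ is close to $y_u^a\otimes y_v^a$. Hence, by \eqref{layerbd}, \eqref{muy}, \eqref{calib} and \eqref{trunc},
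\begin{equation}\label{newcost}
\Lim\frac{\rD(F_{b-a}\mid\cO^a)}{sN}\le\E_\pi\phi(\lambda_a)+o(1)\le\E_\pi[\lambda_a\Theta_a]+\eps^2+o(1).
\end{equation}

For the inner edges, use \eqref{innerbd} with $\Theta(u,v)=\log(\eps+\lambda(y_u^a,y_v^a))$. The labels $\mu^a$ have the same limiting distribution in almost every block. So the logarithmic term in \eqref{innerbd} is on average at most
\[
\log(\eps+\E_\pi\lambda_a)+o(1)\le\eps+o(1).
\]

The vectors $y^a$ involve $U_e$ only through $\max(U_e,u_a)$. So the mean of $\Theta(X_e)$ over $B_a$ equals its mean over $E_{i+1}$. There we may replace $y^a$ by $\mu^a$. This is allowed by \eqref{muy}, because the seeds have degrees at most $\Delta$ and $\eta$ was chosen after $t_{i+1}$. The mean is therefore $\E_\pi[W_{i+1}\Theta_a]+o(1)$.

Now $-\log(1/\eps)\le\Theta_a\le\log(T+1)$. By \eqref{plateau}, \eqref{trunc} and \eqref{calib},
\begin{equation}\label{oldcost}
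\Lim\frac{\rD(X_{B_a}\mid\cO^a)}{sN}\ge\E_\pi[W_{i+1}\Theta_a]-\eps-o(1)\ge\E_\pi[\lambda_a\Theta_a]-3\eps-o(1).
\end{equation}
Since $bs\le\rho t$, \eqref{telescope}, \eqref{newcost} and \eqref{oldcost} give $K'\le K+O(\eps\rho t)$.

\step5{The other two parameters.}
Apply \eqref{layerbd} to each new layer, conditioning on $\cH_i$, $\tau$ and the preceding new layers. This gives
\[
K'^\sigma\le K^\sigma-R_i+\rho t\bigl(\E_\pi\phi(w)+o(1)\bigr).
\]
As $\phi(w)\le\phi(W_i)$, \eqref{energy} yields $K'^\sigma\le K^\sigma+2\rho t$.

Let $d_u(j)=-1$ if $N_j(u)<a(\sigma_u,j)$ in $G_i$, and $d_u(j)=1$ otherwise. Put
\[
d(u,v)=d_u(\chi(\sigma_v))+d_v(\chi(\sigma_u)).
\]
By (P1) this is a function of the two classes. Adding a set of edges to $G_i$ changes the defect by at least the sum of $d$ over these edges, by convexity. The change exceeds this sum by at most twice the number of new edge-ends at vertices that receive more than one.

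Apply the lower bound to $E_i$ and the upper bound to the new layers. The number of new edges at a vertex is dominated by a Poisson variable of mean $2T\rho t$. Hence
\[
\mathcal E'-\mathcal E\le(1-\eps)\rho t\,\E_\pi[wd]-\rho t\,\E_\pi[W_id]+O\bigl((T\rho t)^2\bigr)+o(1).
\]
This is $O(\eps\rho t)$, by \eqref{trunc} and the choice of $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Ttransfer}]
Start with $k$ independent blocks, with all inner edges visible. Then $\rho=\gamma$, $\mathcal E=0$, $K\le\kappa$ and $K^\sigma\le\kappa+\log|S|$. Apply Lemma~\ref{Lstep} repeatedly until $\rho<\eps$, which takes finitely many steps.

The sum of $\rho t$ over all the steps is at most $\gamma$. Since $K^\sigma\ge0$, its sum over the steps of type (a) is at most $\eps(\kappa+\log|S|+2\gamma)$. Finally, hide the remaining inner edges. We then have $K\le\kappa+C\eps$ and $\mathcal E\le C\eps$, where $C$ does not depend on $\eps$.

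Under the null law, the union of the visible layers has law $\Pi_{N,\theta}$, where $\theta$ is their total duration. Taking the union does not increase relative entropy. The theorem follows on rescaling $\eps$.
\end{proof}

\section{Random graphs with given degrees}\label{Sdeg}

In this section we prove Theorem~\ref{Tlg}. Let $D$ have the limiting degree distribution. We may assume that $\gamma=\E D/2>0$. For a distribution $\nu$ on $S$ and a multigraph $G$ on $n$ vertices, put
\[
\Psi(G)=\min_\sigma\Bigl(\df(G,\sigma)+\sum_{s\in S}\bigl|\,|\sigma^{-1}(s)|-\nu_sn\bigr|\Bigr).
\]
We regard $G_n$ as a uniformly random list of ordered pairs with the prescribed degrees $d_v$.

\begin{lemma}\label{Lconf}
Suppose that for infinitely many $n$, a proportion $e^{-o(n)}$ of these lists have a spin assignment with defect $0$, whose spin frequencies tend uniformly to $\nu$. Then $\E\Psi(G_n)=o(n)$ along the whole sequence.
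\end{lemma}

\begin{proof}
There are $(2m)!/\prod_vd_v!$ lists. So Theorem~\ref{Ttransfer} applies with
\[
\kappa=2\gamma-2\gamma\log(2\gamma)+\E\log D!\,.
\]
Suppose that $\E\Psi(G_{N_j})\ge\eta N_j$ along some sequence $N_j\to\infty$. Take $G$ from the theorem, with $\eps$ small and $n$ and $j$ large. Then $\E\Psi(G)\le2\eps N$.

Let $\mathbf d$ be the degree sequence of $G$, and let $\mathbf d^0$ consist of $k$ copies of the degree sequence of $G_n$. The demands at a vertex sum to its degree in the seed, so $\E\|\mathbf d-\mathbf d^0\|\le\eps N$.

Under $\Pi_{N,\theta}$, a degree sequence with $M$ edges has probability at most $(2M)!/(N^{2M}\prod_vd_v!)$. There are $e^{o_\eps(1)N}$ sequences within distance $\sqrt\eps N$ of $\mathbf d^0$, and each has probability at most $e^{-(\kappa-o_\eps(1))N}$. For $G$, this set of sequences has probability at least $1-\sqrt\eps$. Hence the law of $\mathbf d$ alone has relative entropy at least $(\kappa-o_\eps(1))N$.

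Given the degrees, $\Pi_{N,\theta}$ is the configuration model. By the chain rule, the law of $G$ given $\mathbf d$ therefore has expected relative entropy $o_\eps(1)N$ with respect to that model.

A switching changes $\Psi$ by at most $8$. So by Azuma's inequality, $\Psi$ is sub-Gaussian in the configuration model, with variance parameter $O(M)$. The Gibbs variational inequality now shows that the mean of $\Psi$ in the configuration model with degrees $\mathbf d$, averaged over $\mathbf d$, is $o_\eps(1)N$.

Finally, two configuration models whose degree sequences are at distance $\ell$ can be coupled to differ in $O(\ell)$ edges, by adding and removing half-edges and switching. After reordering and adding fewer than $n$ isolated vertices, $\mathbf d$ is within $O(\eps N)$ of the degree sequence of $G_{N_j}$ on average. So $\E\Psi(G_{N_j})=o_\eps(1)N_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tlg}]
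For a law $\mu$ on coloured balls, let $\delta_n(\mu)$ be its distance from $\cQ_{R,q}(G_n)$. By Azuma's inequality, $\delta_n(\mu)-\E\delta_n(\mu)\pto0$. We claim that
\begin{equation}\label{liminf}
\liminf\E\delta_n(\mu)=0\quad\Longrightarrow\quad\lim\E\delta_n(\mu)=0 .
\end{equation}

Given a colouring, let $\ty_0(v)$ be the colour of $v$. Let $\ty_{j+1}(v)$ consist of $\ty_0(v)$ and the multiset of the values $\ty_j(u)$ at the neighbours $u$ of $v$. In a tree, $\ty_R(v)$ determines the coloured ball of radius $R$. This follows by induction, since the branch at a neighbour is the ball around that neighbour with one branch of known shape removed.

Give $v$ the new colour $(\ty_0(v),\dots,\ty_R(v))$. Let its spin consist of this new colour and, as demands, the numbers of its neighbours of each new colour. This assignment has defect $0$, and only finitely many spins can arise.

Assume the left side of \eqref{liminf}. Along a subsequence, at least half of the lists have only $o(n)$ vertices near short cycles, and have a colouring whose law of balls tends to $\mu$. Keep the most common vector of spin counts, and pass to a further subsequence. Then the hypothesis of Lemma~\ref{Lconf} holds for some $\nu$.

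So for all large $n$, \whp\ $G_n$ has a spin assignment with defect $o(n)$ and frequencies $\nu+o(1)$. Colour each vertex by the value of $\ty_0$ in its spin. If no vertex within distance $R$ of $v$ contributes to the defect, then by induction on $j$ the values $\ty_j$ in the spin of $v$ are the true ones. As $G_n$ has few short cycles, the law of the coloured balls tends to $\mu$. This proves \eqref{liminf}.

Let $\cQ$ be the set of those $\mu$ with $\E\delta_n(\mu)\to0$. It is compact, and by taking a finite net we see that \whp\ all its points are close to $\cQ_{R,q}(G_n)$.

Conversely, suppose that along a subsequence, with probability bounded below, $\cQ_{R,q}(G_n)$ has a point at distance at least $\eps$ from $\cQ$. By finite nets and concentration, for every $\eta>0$ there is a $\mu_\eta$ at distance at least $\eps-\eta$ from $\cQ$ with $\liminf\E\delta_n(\mu_\eta)\le\eta$. A limit point of the $\mu_\eta$ as $\eta\to0$ contradicts \eqref{liminf}.

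The statement for $G(n,d)$ follows because the configuration multigraph is simple with probability bounded away from $0$ \cite{JLR}.
\end{proof}

\section{Convergence of the spread}\label{Sspread}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
For an integer $L$, let $V_L$ be the set of vertices of $G$ in components with more than $L$ vertices. Let $\Phi_L(G)$ be the largest variance, at a uniform vertex of $V_L$, of a Lipschitz function with values in $\{-L,\dots,L\}$. Membership of $V_L$ is decided by the ball of radius $L$. In all the graphs considered below, $V_L$ has linear size \whp

Any $f$ with values in $\{-L,\dots,L\}$ can be \emph{repaired}, by replacing it with
\[
\tilde f(v)=\min_u\bigl(f(u)+\operatorname{dist}(u,v)\bigr).
\]
This function is Lipschitz and has values in the same set. It equals $f$ at every vertex whose ball of radius $2L$ contains no edge on which $f$ violates the Lipschitz condition.

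\step1{Bounded degrees.}
Let $G_n$ be as in Theorem~\ref{Tlg}, and regard the values of $f$ as colours. Consider the laws in the limit of $\cQ_{2L,2L+1}(G_n)$ that are supported on balls with Lipschitz colourings. The quantity $\Phi_L(G_n)$ converges in probability to the largest value, over these laws, of the variance of the root colour given that the root lies in $V_L$. The upper bound follows from compactness. The lower bound follows by repairing an approximating colouring.

\step2{The graph $G_{n,c/n}$.}
Up to $o(n)$ edges, this graph is a Poisson multigraph. Given its degrees, that multigraph is a configuration model. By the coupling used in Lemma~\ref{Lconf}, $G_{n,c/n}$ can therefore be coupled with a configuration multigraph $G_n^\Delta$ so that they differ in $o_\Delta(1)n$ edges on average. Here $G_n^\Delta$ has deterministic degrees, whose distribution tends to the Poisson law truncated at $\Delta$, and $o_\Delta(1)\to0$ as $\Delta\to\infty$.

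The balls of radius $2L$ in $G_{n,c/n}$ have bounded mean square size. By the Cauchy--Schwarz inequality, only $o_\Delta(1)n$ of them, on average, meet an edge on which the two graphs differ. Repairing in each direction gives
\[
\limsup_n\E|\Phi_L(G_{n,c/n})-\Phi_L(G_n^\Delta)|=o_\Delta(1).
\]
By Step 1, $\Phi_L(G_{n,c/n})$ converges in probability to a constant.

\step3{Removing the truncation.}
Let $H$ be $G(n,d)$ or $H_{n,c/n}$, and let $G$ be the whole random graph. By \cite[Theorems 2.1 and 3.1]{AJM}, there is $c_1>0$ such that \whp\ every Lipschitz function on $H$ differs from its median by more than $x$ on at most $Ce^{-c_1\sqrt x}|V(H)|$ vertices, for all $x$.

Take an integer-valued function attaining the spread, with median $0$, and truncate it to $[-L,L]$. Its variance changes by an amount that tends to $0$ as $L\to\infty$. Moreover, \whp\ $V_L$ contains $V(H)$ and at most $Ce^{-c_2L}n$ other vertices, by the exponential tail of the sizes of the small components.

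Hence \whp\ $|\spr(H)-\Phi_L(G)|\le\eps_L$, where $\eps_L\to0$. The limits of $\Phi_L(G)$ thus form a Cauchy sequence in $L$, and $\spr(H)$ converges in probability to their limit.
\end{proof}

\section{$G_{n,c/n}$ with $c$ close to $1$ and with $c$ large}\label{Sends}

In this section, either $c>1$ is fixed, or $c=1+\eps$ with $\eps\to0$ and $\eps^3n\to\infty$. Define $\mu<1$ by $\mu e^{-\mu}=ce^{-c}$, and put $\lambda=1-\mu$. Then $\mu\le1/c$, and $\lambda$ has the order of $\min(c-1,1)$. The constants $C$ and $c_i$ below are absolute.

We use the description of the giant by Ding, Kim, Lubetzky and Peres \cite[Theorem 2]{DKLP} and by Ding, Lubetzky and Peres \cite[Theorem 1]{DLP}. They show that any property holding \whp\ in the following model holds \whp\ for $H_{n,c/n}$.

\begin{enumerate}
\item Take $n$ independent Poisson variables, with a Gaussian mean that is $(1+o(1))(c-\mu)$ \whp\ Discard those below $3$, and condition on an even sum. The \emph{kernel} is the random multigraph with these degrees $d_v$.
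\item Replace its edges by paths with independent geometric lengths of mean $1/\lambda$.
\item Attach an independent Poisson$(\mu)$ Galton--Watson tree to every vertex.
\end{enumerate}

Let the kernel have $N$ vertices and $M$ edges, and call the sum of the degrees in a vertex set its \emph{volume}. There is an absolute $\alpha>0$ such that \whp\ every set of volume $x\le M$ is left by at least $\alpha x$ kernel edges. See \cite[Lemma 5.3]{BKW} and \cite[Lemma 3.5]{DKLP}.

\begin{lemma}\label{Lmoment}
With high probability, every Lipschitz function $f$ on $H=H_{n,c/n}$ satisfies $\av_u(f(u)-a)^4\le C\lambda^{-4}$ for some real $a$.
\end{lemma}

\begin{proof}
We work in the model. By Chebyshev's inequality, \whp\ the path lengths satisfy $\sum_ee^{\lambda\ell_e/4}\le CM$. Let $a$ be a median of $f$ on the kernel, with the vertices weighted by degree. For $x\ge0$, let $2M\psi(x)$ be the volume of the set of kernel vertices with $f>a+x$.

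At least $2\alpha M\psi(x)$ kernel edges leave this set. At least half of them have length at most $\ell=C\lambda^{-1}\log(1/\psi(x))$. Their ends in the set have $f\le a+x+\ell$, so
\[
\psi(x+\ell)\le(1-\alpha/2)\psi(x).
\]
Thus $\psi$ falls from $2^{-j}$ to $2^{-j-1}$ within distance $Cj/\lambda$, and so $\psi(x)\le Ce^{-c_3\sqrt{\lambda x}}$. The same argument applies to $-f$. Therefore
\begin{equation}\label{kernel}
\sum_vd_v(f(v)-a)^8\le CM\lambda^{-8}.
\end{equation}

Assign each path, with the trees on its interior vertices, to one of its ends. Assign to each kernel vertex its own tree as well. Let $m_v$ be the number of vertices assigned to $v$. Let $h_v$ be their largest distance from $v$ along these paths and trees.

For fixed $j\ge2$, the $j$th moments of the size and the height of one tree are $O(\lambda^{1-2j})$ and $O(\lambda^{1-j})$. The number of interior vertices of a path has $j$th moment $O(\mu\lambda^{-j})$. So, given the kernel, the pairs $(m_v,h_v)$ are independent, with
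\[
\E m_v^j=O\bigl((1+\mu d_v)^j\lambda^{-2j}\bigr),\qquad\E h_v^j=O\bigl((1+\mu d_v)\lambda^{-j}\bigr).
\]
Since $\mu c\le1$, Chebyshev's inequality shows that \whp
\[
\sum_v\frac{m_v^2}{d_v}\le\frac{CN}{c\lambda^4},\qquad\sum_vd_vh_v^8\le\frac{CcN}{\lambda^8},\qquad M\le CcN,\qquad N\le C\lambda^3n .
\]
By \eqref{kernel} and the Cauchy--Schwarz inequality,
\[
\sum_{u\in V(H)}(f(u)-a)^4\le\sum_vm_v\bigl(|f(v)-a|+h_v\bigr)^4\le CN\lambda^{-6}\le C\lambda^{-3}n .
\]
Finally, $|V(H)|\ge\lambda n/2$ \whp
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tends}]
Lemma~\ref{Lmoment} gives $\spr(H_{n,c/n})\le C\lambda^{-2}$ \whp\ This proves both upper bounds near $c=1$. The lower bound $\Omega(\eps^{-2})$ is \cite[Theorem 1.4]{AJM}. If $(c-1)^2\beta_c$ tended to $0$ along a sequence $c\downarrow1$, we could contradict that bound by letting $c=c(n)$ run slowly through the sequence.

Now let $c$ be large, and put $\eta=2/\sqrt c$. Since $4^ne^{-c\eta^2n}\to0$, \whp\ any two disjoint sets of at least $\eta n$ vertices are joined by an edge.

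Let $f$ be an integer-valued Lipschitz function on the giant. Let $j$ be the least integer such that $f\le j$ on at least $\eta n$ vertices. Then $f\ge j+2$ on fewer than $\eta n$ vertices. So $f\in\{j,j+1\}$ at all but $2\eta n$ vertices.

By Lemma~\ref{Lmoment}, the fourth moment of $f-j-1/2$ is bounded by an absolute constant. By the Cauchy--Schwarz inequality, the variance of $f$ is at most $1/4+O(\sqrt\eta)$. On the other hand, the indicator of half of the vertices has variance $1/4-o(1)$. Hence $\beta_c\to1/4$.
\end{proof}

\section{Open problems}\label{Sopen}

Our proof of Theorem~\ref{Tmain} gives neither the values of the limits nor a rate of convergence.

\begin{problem}
Find formulae for $\alpha_d$ and $\beta_c$, and estimate the speed of convergence.
\end{problem}

Theorem~\ref{Tends} settles one half of Problem 8.4 of \cite{AJM}. The other half remains.

\begin{problem}
Is $\beta_c$ decreasing in $c$?
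\end{problem}

Near the critical point we have determined only the order of the spread.

\begin{problem}
Does $\eps^2\spr(H_{n,(1+\eps)/n})$ converge in probability to an absolute constant when $\eps\to0$ and $\eps^3n\to\infty$?
\end{problem}

\end{document}
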